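\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Sn}{{\mathbb S}_n}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{convention}[equation]{Convention}
\newtheorem{remark}[equation]{Remark}

\begin{document}

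\title{$EO_n$--Orientations and Characteristic Classes for Wilson Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55N22; Secondary 55N34, 55P43, 55R40}

\begin{abstract}
We show that every higher real $K$--theory $E_n^{hG}$ has an $E_\infty$--orientation by the Thom spectrum $MW_{n+1}$ of the Wilson space $\Omega^\infty\Sigma^{2n+2}MU$, and that the index $n+1$ is optimal. We construct characteristic classes and use them to split $MW_{n+1}$, $K(n)$--locally, into a wedge of higher real $K$--theories. This gives analogues of the Witten orientation and of the Anderson--Brown--Peterson splitting at all heights and primes.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Spin bordism is understood by means of real $K$--theory. The Atiyah--Bott--Shapiro orientation turns the $KO$--Pontryagin classes into characteristic numbers, and Anderson, Brown and Peterson \cite{ABP67} used these to split $MSpin$. At chromatic height two the orientation is provided by the Witten genus \cite{AHS01,AHR10}. With a splitting of $MString$ in view, Laures and Olbermann \cite{LO16} determined the $TMF_0(3)$--characteristic classes of string bundles. Laures and Schuster \cite{LS19} and Tokic \cite{Tok24} then obtained $K(2)$--local splittings after smashing with an auxiliary ring spectrum.

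At an arbitrary height $n$ and prime $p$, the analogues of $KO$ and $TMF$ are the higher real $K$--theories of Hopkins and Miller. Put $q=p^n$ and let $E=E_n$ be the Lubin--Tate spectrum of the Honda formal group over $\F_q$. The extended stabilizer group $\G=\Sn\rtimes\Gal(\F_q/\F_p)$ acts on $E$, and the theories in question are the spectra $E^{hG}$ for the finite subgroups $G\subset\G$.

It is less clear what should replace $MSpin$ and $MString$. The higher connected covers of $BO$ do not work: Hovey \cite{Hov97} showed that for $p>3$ none of them orients the higher real $K$--theory $EO_{p-1}$. Hovey and Ravenel \cite{HR95} proposed Thom spectra of Wilson spaces instead, and asked for an orientation at height $p-1$. At that height Chatham \cite{Cha22} constructed a unital map of spectra, using a Wilson space of connectivity about $4p$. At general heights, the results we know of concern groups of order $p$ and say that large multiples of a vector bundle are orientable \cite{KW15,BC22}. In this work we carry out the whole program of characteristic classes, orientation and splitting for all $n$, $p$ and $G$.

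For $k\ge1$ consider the Wilson space
$$W_k=\Omega^\infty\Sigma^{2k}MU.$$
The Conner--Floyd map and the Bott map give $\Sigma^{2k}MU\to\Sigma^{2k}ku\to ku$, and hence an infinite loop map $W_k\to BU\langle2k\rangle\to BU$. Its Thom spectrum $MW_k$ is an $E_\infty$--ring. It is the bordism theory of manifolds whose stable normal bundle is lifted to a class in $MU^{2k}$. The spaces $BU$, $BSU$ and $BU\langle6\rangle$ are retracts of $W_1$, $W_2$ and $W_3$. Unlike the higher covers of $BU$, all the $W_k$ have torsion free homology. Our first result describes their characteristic classes.

\begin{thm}\label{classes}
Let $k\ge n+1$ and let $G$ be a finite $p$--subgroup of $\Sn$. There are classes $y_1,y_2,\ldots\in E^0W_k$ such that
$$E^0W_k\cong E^0[\![\,gy_i\mid g\in G,\ i\ge1\,]\!].$$
Each monomial $\mu$ in these variables lifts to $(E^{hG_\mu})^0W_k$, where $G_\mu$ is its stabilizer. The lifts define an equivalence
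$$L_{K(n)}\big(E^{hG}\wedge W_{k+}\big)\simeq L_{K(n)}\bigvee_\mu E^{hG_\mu},$$
in which $\mu$ runs through representatives of the $G$--orbits of monomials.
\end{thm}

To pass from characteristic classes to characteristic numbers one needs an orientation. Write $K_0X$ for the reduction of the completed homology $E_0^\vee X$ modulo the maximal ideal $\m\subset E_0$. Our main result is:

\begin{thm}\label{main}
Let $G$ be a finite subgroup of $\G$.
\begin{enumerate}
\item For $k\ge n+1$ there is a map of $E_\infty$--rings
$$MW_k\lra E^{hG}.$$
The homotopy classes of such maps are in bijection with the $G$--equivariant $\F_q$--algebra homomorphisms $K_0MW_k\to\F_q$.
\item If $k\le n$ and $G\cap\Sn$ contains an element of order $p$, then there is not even a unital map of spectra $MW_k\to E^{hG}$.
\item If $H\subset\G$ is closed and infinite, there is no unital map $MW_k\to E^{hH}$ for any $k$.
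\end{enumerate}
\end{thm}

For $n=1$ and $n=2$ the index $n+1$ is the one known from $MSU\to KO$ and $MU\langle6\rangle\to TMF$. For $n=p-1$ the theorem answers the question of Hovey and Ravenel multiplicatively and in the least possible degree $2p$, see Remark \ref{HR}.

The orientations and the characteristic classes together determine the $K(n)$--local homotopy type of the bordism spectrum.

\begin{thm}\label{splitting}
Let $k\ge n+1$.
\begin{enumerate}
\item There is an equivalence
$$L_{K(n)}MW_k\simeq L_{K(n)}\bigvee_{G}\ \bigvee_{i\in\N}E^{hG},$$
where $G$ runs through the finitely many conjugacy classes of finite subgroups of $\G$.
\item For each finite $G$ there is an $E_\infty$--orientation $L_{K(n)}MW_k\to E^{hG}$ which admits a section. If $G$ is a maximal finite subgroup, every $E_\infty$--orientation admits one.
\item An element of $\pi_*L_{K(n)}MW_k$ vanishes if and only if its $E^{hG}$--characteristic numbers vanish for all finite $G$.
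\end{enumerate}
\end{thm}

All splittings in this paper are $K(n)$--local. We do not settle the conjectured splitting of the connective spectrum $MString$ itself.

The paper is organized as follows. In Section \ref{secclasses} we show that the primitives of $K_0W_k$ form a projective $G$--module for $k\ge n+1$, and we deduce Theorem \ref{classes}. For large $k$ the projectivity comes from a finite complex of J.~Smith. We descend to $k=n+1$ with a Koszul complex, whose homology is computed in Appendix \ref{appkoszul} from the Hopf ring of Ravenel and Wilson. In Section \ref{secorient} the cofreeness theorem of Burklund, Schlank and Yuan converts the projectivity into the vanishing of all obstructions to an orientation. In Section \ref{secsplit} we construct the splitting with multiplicative norms. This uses two facts about profinite actions, which are proved in Appendix \ref{appprofinite}.

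\section{Wilson spaces and characteristic classes}\label{secclasses}

In this section we study the action of finite subgroups of $\G$ on the homology of Wilson spaces, and we prove the first theorem.

\begin{convention}
Spectra are localized at $p$. Smash products and wedges which involve $K(n)$--local spectra are $K(n)$--localized, so that $E_*^\vee X=\pi_*(E\wedge X)$. We use the notation $K_0X=E_0^\vee X/\m$ only when $E^\vee_*X$ is even and is the completion of a free module, and we write $K^0X$ for the $\F_q$--dual. For a group $G$ we let $G$--equivariant mean Borel equivariant. For finite $G$, homotopy orbits and homotopy fixed points agree in $K(n)$--local spectra \cite{HS96}. In particular $(E\wedge X)^{hG}\simeq E^{hG}\wedge X$.
\end{convention}

We fix a coordinate $x\in E^0\CP^\infty$ whose formal group law reduces to the Honda law $\Gamma$, with $[p](x)=x^q$. The group $\G$ acts faithfully on $K^0\CP^\infty=\F_q[\![x]\!]$ by continuous ring automorphisms. The subgroup $\Sn$ acts by substituting automorphisms of $\Gamma$. It is the group of units in the maximal order $\cO_D=\operatorname{End}(\Gamma)$ of a division algebra $D$ over $\Q_p$.

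For a finite group $G\subset\G$ we denote by $G_0$ a Sylow $p$--subgroup of $G\cap\Sn$. Traces of finite fields are surjective and $[G\cap\Sn:G_0]$ is prime to $p$. Hence there is $\zeta\in\F_q$ with
\begin{equation}\label{zeta}
\sum_{g\in G/G_0}g\zeta=1.
\end{equation}

We will often use the multiplicative norm. Let a finite group $H$ act on an $E_\infty$--ring $C$, and let $t\colon X\to C$ be a map of spectra. The smash power $C^{\wedge H}$ is the $E_\infty$--ring with $H$--action which is induced from $C$. So there is an equivariant multiplication $C^{\wedge H}\to C$, informally $(c_h)\mapsto\prod h(c_h)$. The \emph{norm} of $t$ is the composite
\begin{equation}\label{norm}
(X^{\wedge H})^{hH}\lra(C^{\wedge H})^{hH}\lra C^{hH}.
\end{equation}
If $X$ is a suspension spectrum we can precompose with the diagonal. This gives a lift of $\prod_hh(t)$ to $(C^{hH})^0X$.

Put $B_k=\Omega^\infty\Sigma^{2k}BP$. Then $W_k$ is a product of spaces $B_j$ with $j\ge k$. We recall the following facts from Wilson \cite{Wil73}, see also \cite[Section 4]{RW77}. For $k\ge1$ the homology of $B_k$ is torsion free, even and of finite type. Its mod $p$ homology and cohomology are polynomial algebras. The double suspension is an isomorphism from the indecomposables $QH_*(B_k;\F_p)$ to the primitives $PH_{*+2}(B_{k+1};\F_p)$. We abbreviate
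$$Q_k=QK_0B_k.$$

\begin{lemma}\label{wilson}
Let $k\ge1$ and let $X$ be $B_k$ or $W_k$.
\begin{enumerate}
\item The bicommutative Hopf algebra $K_0X$ is polynomial as an algebra. As a coalgebra it is the divided power coalgebra on its primitives. In particular it is irreducible and its Verschiebung is surjective.
\item The double suspension $\tilde K_0S^2\otimes Q_k\to PK_0B_{k+1}$ is a $\G$--equivariant isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
The skeletal filtration of $K_0X$ has associated graded Hopf algebra $H_*(X;\F_q)$. The first statement follows by lifting polynomial generators of homology to $K_0X$, and polynomial generators of cohomology to $K^0X$. The lifted homology generators form a basis of $Q_k$. The leading terms of their double suspensions form a basis of $PH_*(B_{k+1};\F_q)$. Since the leading term of any primitive is primitive, the second statement follows.
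\end{proof}

The next lemma is a standard use of the Smith idempotents \cite[Appendix C]{Rav92}; compare the discussion of such complexes in \cite{Car24}.

\begin{lemma}\label{smith}
Let $G$ be a finite $p$--subgroup of $\Sn$. There is a finite spectrum $Z$ with even cells and with bottom cell in dimension $0$, such that $K_0Z$ is a free $\F_q[G]$--module.
\end{lemma}
\begin{proof}
The series $g(x)$ are distinct nonzero elements of the field $\F_q(\!(x)\!)$. By the Vandermonde determinant, $\sum_gg(x)^i\ne0$ for some $i\ge1$. So for large $N$ the element $\sum_gg$ acts nontrivially on $V=\tilde K_0\CP^N$. This element spans the socle of the self--injective local ring $\F_q[G]$. Hence $V=F\oplus U$ with $F$ free and nonzero.

For $j=(p-1)\binom{N+1}2$ there is an idempotent $e\in\Z_{(p)}[\Sigma_j]$ such that, for a vector space $V'$ in characteristic $p$, one has $eV'^{\otimes j}\neq0$ if and only if $\dim V'\ge N$ \cite[Appendix C]{Rav92}. Now $V^{\otimes j}$ is the $\Sigma_j\times G$--equivariant sum of $U^{\otimes j}$ and a free $G$--module, and $eU^{\otimes j}=0$. So $eV^{\otimes j}$ is free and nonzero. We take for $Z$ the appropriate even desuspension of $e\Sigma^\infty(\CP^N)^{\wedge j}$.
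\end{proof}

Write $\PP$ for the free $E_\infty$--ring functor and $\PP_E$ for the free $K(n)$--local $E_\infty$--$E$--algebra functor. If $M$ is a wedge of copies of $E$, then $\pi_*\PP_EM$ is even and is the completion of a free module \cite{Str98,Rez09}. Hahn, Raksit and Wilson \cite{HRW22} used the even cells of $MU$ to map Wilson spaces into even $E_\infty$--rings. The following is an equivariant form of that argument.

\begin{lemma}\label{free}
Let $G$ and $Z$ be as in Lemma \ref{smith}; we allow $G=1$ and $Z=S^0$. Suppose that $\Sigma^{2k-1}Z$ is the suspension spectrum of a connected space. Let $Y$ be a spectrum of finite type with cells in even dimensions $\ge2k$. Then $E\wedge\Sigma^\infty_+\Omega^\infty(Y\wedge Z)$ is $G$--equivariantly equivalent to $\PP_EM$, where $M$ is a wedge of copies of $G_+\wedge E$.
\end{lemma}
\begin{proof}
The functor $\Sigma^\infty_+\Omega^\infty$ from connective spectra to $E_\infty$--rings is left adjoint to $gl_1$ \cite{ABGHR14}, so it preserves colimits. For a connected pointed space $X$ it takes $\Sigma^\infty X$ to $\PP\Sigma^\infty X$. Indeed, both rings corepresent pointed maps from $X$ to a component of the infinite loop space.

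Build $Y$ one cell at a time, with $Y_0=0$ and $Y_{i+1}=Y_i\cup e^{2j}$. Put $C_i=E\wedge\Sigma^\infty_+\Omega^\infty(Y_i\wedge Z)$. Then
$$C_{i+1}\simeq C_i\wedge_{\PP\Sigma^{2j-1}Z}S^0,$$
where the equivariant map $\PP\Sigma^{2j-1}Z\to C_i$ is given by an element of $\pi_{2j-1}F(Z,C_i)^{hG}$.

Assume that $C_i$ has the asserted form, so that it is even. By Nakayama's lemma $E_0Z$ is free over the twisted group ring of $G$ with coefficients in $E_0$. Therefore $E\wedge\Sigma^{2j}Z$ is a wedge of copies of $G_+\wedge E$, and the $G$--module $\pi_*F(Z,C_i)$ is even and coinduced. It follows that the attaching element vanishes. Hence $C_{i+1}\simeq C_i\wedge\PP\Sigma^{2j}Z$ as equivariant $C_i$--algebras. Now pass to the colimit.
\end{proof}

Multiplication by $v_i\in\pi_*BP$ gives commuting equivariant maps $Q_{k+p^i-1}\to Q_k$. The bound $n+1$ in our theorems comes from the next statement, which is proved in Appendix \ref{appkoszul}.

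\begin{prop}\label{koszul}
For $k\ge n$ the Koszul complex of $v_1,\dots,v_n$,
$$0\to Q_{k+\sum_{i=1}^n(p^i-1)}\to\dots\to\bigoplus_{i=1}^nQ_{k+p^i-1}\to Q_k\to0,$$
is exact.
\end{prop}

\begin{thm}\label{projective}
Let $k\ge n+1$ and let $G\subset\G$ be finite. Then $PK_0W_k$ is free over $\F_q[G_0]$ and projective over $\F_p[G]$.
\end{thm}
\begin{proof}
By \eqref{zeta} the identity of $PK_0W_k$ is a transfer from $G_0$ to $G$. So the second claim follows from the first, and we may assume $G=G_0$. Then $G$ acts trivially on $\tilde K_0S^2$. By Lemma \ref{wilson} it suffices to show that $Q_k$ is free for $k\ge n$.

Let $Z$ be as in Lemma \ref{smith}. For large $k$ Lemma \ref{free} applies to $Y=\Sigma^{2k}BP$. It shows that $K_0\Omega^\infty(Y\wedge Z)$ is a tensor product of $|G|$ subalgebras which are freely permuted by $G$. The augmentation is invariant, so the indecomposables form a free module. Since $Y$ is a retract of $Y\wedge Z$, the module $Q_k$ is a summand of this one. Thus $Q_k$ is free for all large $k$.

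Now use descending induction on $k\ge n$. Proposition \ref{koszul} gives a finite resolution of $Q_k$ by free modules. As $\F_q[G]$ is self--injective and local, $Q_k$ is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes}]
Write $W=W_k$ and $P=PK_0W$. Choose a basis $\{ge_i\}$ of $P$ which is freely permuted by $G$. Extend the functional dual to $e_i$ to an element $\bar y_i\in\tilde K^0W$, and lift it to $y_i\in\tilde E^0W$. For each skeleton $W^{(s)}$, almost all of these functionals vanish on the finite dimensional space $P\cap K_0W^{(s)}$. So we can choose the extensions and the lifts such that the skeletal filtration of $y_i$ tends to infinity.

The functionals $g\bar y_i$ define a linear retraction $K_0W\to P$. It induces a coalgebra map from $K_0W$ to the divided power coalgebra on $P$, which is the identity on primitives. By Lemma \ref{wilson} this map is an isomorphism. In other words, the monomials in the $g\bar y_i$ define an isomorphism
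\begin{equation}\label{monomials}
K_0W\cong\bigoplus\F_q.
\end{equation}
This gives the description of $E^0W$.

The group $G$ permutes the variables freely. Hence each monomial has the form $\mu=\prod_{h\in G_\mu}h(\mu_0)$ for some monomial $\mu_0$. For $\mu\ne1$ the class $\mu_0$ comes from a quotient $W/W^{(s_\mu)}$, where $s_\mu$ tends to infinity with $\mu$. Its norm is a map $\Sigma^\infty W/W^{(s_\mu)}\to E^{hG_\mu}$ which lifts $\mu$. By connectivity, the wedge of the spectra $\Sigma^\infty W/W^{(s_\mu)}$ agrees with their product. So these lifts and the class $1$ assemble to an equivariant map of $E$--modules
$$E\wedge W_+\lra\bigvee_\mu F(G/G_{\mu+},E).$$
It is an equivalence by \eqref{monomials}. The theorem follows by taking homotopy fixed points.
\end{proof}

\section{Units and the orientation}\label{secorient}

The $E_\infty$--orientations of $E$ by $MW_k$ form a torsor under the group
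$$M_k=[\Sigma^{2k}MU,gl_1E].$$
In this section we show that $M_k$ has no higher $G$--cohomology for $k\ge n+1$, and we deduce the main theorem. The spectra which we map to $gl_1E$ are always connected. Hence $\pi_0gl_1E$ plays no role, and we may treat $gl_1E$ as a $p$--local spectrum.

Let $\mathbb T$ be Rezk's monad of power operations \cite{Rez09}. If $M$ is a wedge of copies of $E$, then $\pi_0\PP_EM$ is the completion of a free $\mathbb T$--algebra. Burklund, Schlank and Yuan proved that $E_0$ is the cofree $\mathbb T$--algebra on its residue field \cite[Section 3]{BSY22}. We use their theorem in the following form.

\begin{thm}[Burklund--Schlank--Yuan]\label{cofree}
Let $C=\PP_EM$, where $M$ is a wedge of copies of $E$. Then reduction modulo $\m$ is a bijection from the homotopy classes of $E_\infty$--$E$--algebra maps $C\to E$ to the $\F_q$--algebra homomorphisms $\pi_0C/\m\to\F_q$.
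\end{thm}

By Lemma \ref{free}, with $G=1$ and $Z=S^0$, the algebra $E\wedge W_{k+}$ is of this form. We obtain an isomorphism
\begin{equation}\label{points}
M_k\cong\Hom_{\F_q\text{--alg}}(K_0W_k,\F_q).
\end{equation}
The map is natural, so it is an isomorphism of $\G$--modules.

\begin{lemma}\label{hopf}
Let $H$ be a bicommutative Hopf algebra over $\F_q$ with a semilinear action of a finite group $G$. Suppose that $H$ is polynomial as an algebra, that it is irreducible with surjective Verschiebung, and that $PH$ is projective over $\F_p[G]$. Then
$$\hat H^*\big(G;\Hom_{\F_q\text{--alg}}(H,\F_q)\big)=0.$$
\end{lemma}
\begin{proof}
Let $X$ be the Weil restriction of $\Spec H$ to $\F_p$. It is a commutative affine group scheme with a $G$--action, and the module in question is $X(\F_p)$. Let $\kappa=\overline\F_p$. The Hopf algebra $H'$ of $X_\kappa$ is the tensor product of the $n$ base changes of $H$ to $\kappa$. It is again polynomial and irreducible with surjective Verschiebung $V$, and $PH'=\kappa\otimes_{\F_p}PH$.

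We work in the abelian category of bicommutative Hopf algebras over $\kappa$. Choose a complete resolution $T_\bullet$ of $\Z$ by finitely generated free $\Z[G]$--modules, and form the complex $C_\bullet=T_\bullet\otimes_{\Z[G]}H'$. Each term is a finite tensor power of $H'$. The complex $PC_\bullet$ is exact because $PH'$ is projective.

The kernel of $V$ on an irreducible Hopf algebra is the restricted enveloping algebra of its primitives, and the formation of enveloping algebras is exact. So the kernel of $V$ on $C_\bullet$ is an exact complex. Since $V$ is surjective on $C_\bullet$, it is bijective on the homology of $C_\bullet$. But $V$ kills primitives, and an irreducible Hopf algebra without primitives is trivial. Hence $C_\bullet$ is exact.

Taking points in an algebraically closed field is an exact functor on commutative affine group schemes \cite[III, \S3]{DG70}. Therefore $\hat H^*(G;X(\kappa))=0$. Finally $H'$ is a domain, so $X$ is an inverse limit of smooth connected algebraic groups. By Lang's theorem, the map $\mathrm{Frob}-1$ has finite nonempty fibres on each of them. So we have an exact sequence of $G$--modules
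$$0\lra X(\F_p)\lra X(\kappa)\xrightarrow{\mathrm{Frob}-1}X(\kappa)\lra0,$$
and the lemma follows.
\end{proof}

The nonexistence statements, and later the splitting, rest on the fact that a Thom class has few symmetries.

\begin{lemma}\label{isotropy}
Let $k\ge1$, let $\kappa$ be a field containing $\F_q$, and let $y\colon K_0MW_k\to\kappa$ be an $\F_q$--linear map with $y(1)=1$. Then the stabilizer of $y$ in $\Sn$ is finite. If $k\le n$ it contains no element of order $p$.
\end{lemma}
\begin{proof}
Let $X$ be a product of copies of $\CP^\infty$. A class in $MU^{2k}X$ gives a map $X\to W_k$ and a virtual bundle $\xi$ of rank zero. The pullback of $y$ to the Thom spectrum of $\xi$ has the form $hU_\xi$. Here $U_\xi$ is the Thom class defined by $x$, and $h$ is a power series over $\kappa$ with constant term $1$. For a line bundle $L$ with Euler class $e$ we have $gU_L=(g(e)/e)\,U_L$.

First let $X=\CP^\infty$. The function $j\mapsto q^{v_p(j)}$ on the positive integers is not a polynomial. So there is $a\ge1$ such that the bundle $\xi=L^a(1-L)^k=\sum_jc_jL^j$ satisfies
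$$\nu=\sum_jc_jq^{v_p(j)}\ne0.$$
This bundle comes from $MU^{2k}\CP^\infty$. If $g$ fixes $y$, then it fixes the Laurent series $f=h\prod_j[j](x)^{c_j}$, which has valuation $\nu$. The field $\kappa(\!(x)\!)$ has degree $|\nu|$ over the closure of $\kappa(f)$. Hence the stabilizer has at most $|\nu|$ elements.

Now suppose that $g$ has order $p$. Then $n=(p-1)r$, and the endomorphism $g-1$ has height $r$. So $g(x)=x+cx^{m+1}+\dots$ with $m=p^r-1$ and $c\ne0$. Take $X=(\CP^\infty)^k$ and $\xi=\prod_{i=1}^k(1-L_i)$. Since $g(h)/h$ is $1$ modulo terms of degree greater than $m$, we have
$$\frac{g(hU_\xi)}{hU_\xi}=1+c\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}\Big(\sum_{i\in I}x_i\Big)^m+\text{terms of higher degree}.$$
The $p$--adic digits of $m$ add up to $n$. For $k\le n$ we can therefore write $m=m_1+\dots+m_k$ with all $m_i>0$ and without carries. The coefficient of $x_1^{m_1}\cdots x_k^{m_k}$ in the sum is, up to sign, a multinomial coefficient prime to $p$. So $g$ does not fix $y$.
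\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\ge n+1$ and let $\mathcal F$ be the connective cover of $F(\Sigma^{2k}MU,\Sigma gl_1E)$. As $MU$ has even cells and $E$ is even, the even homotopy groups of $\mathcal F$ vanish. The odd ones are $\pi_{2j+1}\mathcal F=M_{k+j}$. These have no higher $G$--cohomology, by \eqref{points}, Lemma \ref{wilson}, Theorem \ref{projective} and Lemma \ref{hopf}. So the homotopy fixed point spectral sequence is concentrated in filtration zero, and
$$\pi_0\mathcal F^{hG}=0,\qquad\pi_1\mathcal F^{hG}=M_k^G.$$

The $J$--homomorphism defines a $G$--fixed point of $\Omega^\infty\mathcal F$. The space $\Map_{E_\infty}(MW_k,E)$ is the space of paths from this point to zero \cite{ABGHR14}. Hence
$$\Map_{E_\infty}(MW_k,E^{hG})\simeq\Map_{E_\infty}(MW_k,E)^{hG}$$
is nonempty, and its set of components is a torsor under $M_k^G$. By the Thom isomorphism and \eqref{points}, the equivariant algebra homomorphisms $K_0MW_k\to\F_q$ form a torsor under the same group. Reduction modulo $\m$ is a map of torsors. This proves the first part.

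For a closed subgroup $H$, a unital map $MW_k\to E^{hH}$ gives a linear map $y\colon K_0MW_k\to\F_q$ with $y(1)=1$ which is fixed by $H\cap\Sn$. So the other two parts follow from Lemma \ref{isotropy}.
\end{proof}

\begin{remark}\label{HR}
The fibre of $MU\to ku$ has even homotopy groups. So any map from a complex with even cells to $BU\langle2k\rangle$ lifts to $W_k$. In particular, over such a complex every $BU\langle2n+2\rangle$--bundle is $E_n^{hG}$--orientable.

Let $\ell$ be the connective Adams summand and $Y_{2p}=\Omega^\infty\Sigma^{2p}\ell$. This Wilson space is a factor of $BU\langle2p\rangle$. Its double delooping has even cells \cite{Wil75}, so $Y_{2p}\to BU$ lifts to $W_p$ as a double loop map. We obtain a map of $E_2$--rings $MY_{2p}\to E_{p-1}^{hG}$ for every finite $G$.
\end{remark}

\section{The $K(n)$--local splitting of $MW_k$}\label{secsplit}

In this section we fix $k\ge n+1$ and write $A=L_{K(n)}MW_k$. We first construct a unital map from a finite product of higher real $K$--theories to $A$. It reduces splitting questions for $A$--modules to equivariant questions about $E$--modules, which we answer with norms. This leads to the proof of Theorem \ref{splitting}.

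Devinatz and Hopkins \cite{DH04} associate to each finite continuous $\G$--set $T$ a $K(n)$--local $E_\infty$--ring $\bE(T)$, contravariantly in $T$. We extend $\bE$ to profinite $\G$--sets by filtered colimits. Then $\bE(\G/H)=E^{hH}$, and $E_*^\vee\bE(T)$ is the ring $C(T,E_*)$ of continuous functions. It follows that $\bE$ takes finite products to smash products. If $N$ is an open normal subgroup of a closed subgroup $H$, then $(E^{hN})^{h(H/N)}\simeq E^{hH}$.

Put $N_a=1+p^a\cO_D$. These are open normal subgroups of $\G$, and $N=N_2$ is torsion free.

\begin{lemma}\label{galois}
There is a unital map of spectra $E\to E^{hN}\wedge A$.
\end{lemma}
\begin{proof}
Write $B=E_0^\vee A$ and $\bar B=B/\m$. Let $V\subset U$ be open subgroups of $N$, with $V$ normal in $U$. We claim that the trace $\bar B^V\to\bar B^U$ is surjective.

Otherwise its image is an ideal which is killed by a homomorphism to an algebraically closed field. As $\bar B$ is integral over $\bar B^U$, this homomorphism extends to a homomorphism $y$ on $\bar B$. The restrictions to $\bar B^V$ of the maps $y\circ g$, for $g\in U/V$, add up to zero. By the linear independence of characters two of them coincide. Two homomorphisms from $\bar B$ to a field which agree on $\bar B^V$ differ by an element of $V$. So $y$ is fixed by a nontrivial element of $N$, which contradicts Lemma \ref{isotropy}.

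It follows that every discrete $\bar B$--module with a semilinear $U$--action has vanishing higher cohomology. We apply this to the modules $\m^jB/\m^{j+1}B$ and pass to the limit. This shows that $H^s_c(U;E^\vee_*A)=0$ for $s>0$ and that $B^U\to\bar B^U$ is surjective. The descent spectral sequence \cite{DH04,BH16} now gives $\pi_0(E^{hU}\wedge A)=B^U$.

Let $A_a=E^{hN_a}\wedge A$ for $a\ge2$. The transfer $A_{a+1}\to A_a$ is $A_a$--linear. By what we have shown, it takes some element of $\pi_0A_{a+1}$ to a unit. Hence $A_a\to A_{a+1}$ has a retraction. The composites of these retractions define a unital map from $E\wedge A=\colim A_a$ to $A_2$, which we restrict to $E$.
\end{proof}

\begin{prop}\label{unital}
There are finite $p$--subgroups $G_1,\dots,G_m$ of $\Sn$ and a unital map of spectra
$$R=E^{hG_1}\times\dots\times E^{hG_m}\lra A.$$
In particular, for each $K(n)$--local $A$--module $M$ the map $M\to R\wedge M$ has a retraction.
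\end{prop}
\begin{proof}
Let $\Pi=\G/N$. It acts on $E^{hN}\wedge A$ with homotopy fixed points $A$. The norm \eqref{norm} of the map of Lemma \ref{galois} is a unital map
$$\bE(\G^\Pi)^{h\Pi}\simeq(E^{\wedge\Pi})^{h\Pi}\lra A.$$
Here $\G$ acts diagonally on $\G^\Pi$ from the left, and $\Pi$ permutes the coordinates. Lemma \ref{barycenter} provides finite subgroups $H_1,\dots,H_m$ of $\G$ and a continuous map $\G^\Pi\to\coprod_i\G/H_i$ which is $\G$--equivariant and $\Pi$--invariant. It induces a ring map $\prod_iE^{hH_i}\to\bE(\G^\Pi)^{h\Pi}$.

It remains to find a unital map $E^{hG_0}\to E^{hG}$ for each finite $G$. The element $\zeta$ of \eqref{zeta} is a $|G_0|$--th power in $\F_q$. So it is the reduction of a norm $w\in\pi_0E^{hG_0}$. The transfer of $w$ to $\pi_0E^{hG}$ becomes a unit in $E_0$, and is therefore a unit. Multiplication by $w$, followed by the transfer and by the inverse of this unit, is the required map.

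The retraction in the last statement is $R\wedge M\to A\wedge M\to M$.
\end{proof}

Let $C$ be a $K(n)$--local $E_\infty$--ring and let $T$ be a second countable profinite $\G$--set. We call an $E_\infty$--map $u\colon C\to\bE(T)$ \emph{separating} if the image of $E_0^\vee C$ in $C(T,\F_q)$ separates the points of $T$.

\begin{prop}\label{section}
Let $u\colon C\to\bE(T)$ be separating. Then $M\wedge u$ has a section for each $K(n)$--local $A$--module $M$. If $C=A$, then $u$ itself has a section.
\end{prop}
\begin{proof}
We first show that $E^{hG}\wedge u$ has a section for each finite $G\subset\G$. An $\F_q$--subalgebra of $C(T,\F_q)$ which separates points is the whole algebra. So $E_0^\vee C\to C(T,\F_q)$ is surjective. By Lemma \ref{permutation} the target has a basis of characteristic functions which is permuted by $G$. Let $\chi_\alpha$ represent the orbits, and let $G_\alpha$ be the stabilizers.

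Lift $\chi_\alpha$ to $\pi_0(E\wedge C)$ and take the norm of the lift in $\pi_0(E\wedge C)^{hG_\alpha}$. Since $\chi_\alpha$ is an invariant idempotent, the norm again lifts $\chi_\alpha$. We obtain equivariant maps of $E$--modules
$$\bigvee_\alpha G/G_{\alpha+}\wedge E\lra E\wedge C\lra E\wedge\bE(T).$$
The composite is an isomorphism on homotopy modulo $\m$, and hence an equivalence. So $E\wedge u$ has an equivariant section, and we pass to homotopy fixed points.

Now let $f\colon X\to Y$ be either of the two maps in the statement. Let $F$ be its fibre and $\delta\colon Y\to\Sigma F$ the boundary map. We have shown that $R\wedge\delta$ is null. So $\delta$ becomes null after composition with $\Sigma F\to R\wedge\Sigma F$. In both cases $F$ is an $A$--module, and Proposition \ref{unital} shows that $\delta$ is null.
\end{proof}

Next we produce separating maps.

\begin{lemma}\label{generic}
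Let $G\subset\G$ be finite and $j\ge1$. There are $j'\ge j$ and a map
$$Y=\bigvee_{i=j}^{j'}\Sigma^{2i}BP\lra gl_1E^{hG}$$
such that its adjoint and the augmentation define a separating map
$$L_{K(n)}\Sigma^\infty_+\Omega^\infty Y\lra E^{hG}\times L_{K(n)}S^0=\bE(\G/G\sqcup\ast).$$
\end{lemma}
\begin{proof}
Let $L=\F_q(\!(x)\!)$. It is a Galois extension of the local field $L^G$, with group $G$. Let $\cO$ be the valuation ring of $L^G$, let $\varpi$ be a uniformizer, and let $\omega\in\F_q^G$ generate the residue field. The norm map $L^\times\to(L^G)^\times$ is open \cite[Chapter V]{Ser79}. So for all large $c$, each $\varphi\in1+\varpi^c\cO$ is the norm of the reduction of a series $\psi\in1+x^jE^0[\![x]\!]$.

Choose $j'\ge j$ larger than the $x$--adic valuation of $\varpi^{c+1}$. The classes $x^j,\dots,x^{j'}\in BP^*\CP^\infty$ define a map $t\colon\CP^\infty/\CP^{j-1}\to\Omega^\infty Y$. On the subcomplex $\CP^{j'}/\CP^{j-1}$ the adjoint of $t$ is split injective in homology. Its cofibre therefore has even cells. So the map $\Sigma^\infty\CP^{j'}/\CP^{j-1}\to gl_1E$ given by $\psi$ extends over $Y$. Composition with the transfer for the $G$--action on $gl_1E$ gives a map $Y\to gl_1E^{hG}$. Its pullback along $t$ reduces to a series $\varphi'\in\cO$ with $\varphi'\equiv\varphi$ modulo $\varpi^{c+1}$.

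We do this three times, on consecutive ranges of indices $i$, for the series
$$\varphi_1=1+\varpi^{c_1},\qquad\varphi_2=1+\varpi^{c_2},\qquad\varphi_3=1+\omega\varpi^{c_3},$$
where $c_1$ and $c_2$ are coprime. Let $Y$ now denote the wedge of the three spectra. The field generated by $\varphi_1'$, $\varphi_2'$ and $\varphi_3'$ contains a uniformizer of $L^G$ and an element with residue $\omega$. So it is dense in $L^G$. As $\G$ acts faithfully on $L$, the common stabilizer of the $\varphi_i'$ in $\G$ is $G$.

The image of $K_0\Omega^\infty Y$ in $C(\G/G\sqcup\ast,\F_q)$ contains the coefficients of the series valued functions $gG\mapsto g\varphi_i'$, $\ast\mapsto1$. These separate the points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting}]
By Lemma \ref{barycenter} there are finitely many conjugacy classes of finite subgroups of $\G$. Let $X$ denote the wedge on the right hand side of part (1).

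By Proposition \ref{unital} the spectrum $A$ is a retract of $R\wedge A$. Theorem \ref{main} gives Thom isomorphisms $E^{hG_i}\wedge A\simeq E^{hG_i}\wedge W_{k+}$. By Theorem \ref{classes} these spectra are countable wedges of higher real $K$--theories. Hence $A$ is a retract of $X$.

For the converse choose polynomial generators $z_i\in\pi_{2i}MU$ such that $z_i$ has Todd genus zero for $i\ge2$. Then $MU$ is a wedge of suspensions of $BP$, indexed by the monomials in those $z_i$ for which $i+1$ is not a power of $p$. The Conner--Floyd map is null on each summand whose monomial is divisible by some $z_i$ with $i\ge2$. Such monomials exist in every large even degree. So we can write
$$\Sigma^{2k}MU\simeq Y_0\vee\bigvee_{i\ge i_0}\Sigma^{2i}BP,$$
where the map to $ku$ is null on the second summand.

Choose a sequence $H_1,H_2,\ldots$ of finite subgroups of $\G$ in which each conjugacy class occurs infinitely often. Cut the second summand into consecutive finite pieces $Y_1,Y_2,\ldots$, where $Y_r$ is given by Lemma \ref{generic} for the group $H_r$. Then
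$$A\simeq A'\wedge C_1\wedge C_2\wedge\cdots$$
as $E_\infty$--rings. Here $A'$ is the localized Thom spectrum of $\Omega^\infty Y_0$, and $C_r=L_{K(n)}\Sigma^\infty_+\Omega^\infty Y_r$. Let $\bar C_r$ be the fibre of the augmentation of $C_r$. Then $\bigvee_rA'\wedge\bar C_r$ is a retract of $A$.

The augmentations make $A'$ an $A$--module. So by Proposition \ref{section} the map
$$A'\wedge C_r\lra(A'\wedge E^{hH_r})\times A'$$
has a section. Hence $A'\wedge E^{hH_r}$ is a retract of $A'\wedge\bar C_r$. By Theorem \ref{main} there is an $E_\infty$--map $A'\to E^{hH_r}$, so $E^{hH_r}$ is a retract of $A'\wedge E^{hH_r}$. Altogether $X$ is a retract of $A$.

Now $X$ is a countably infinite wedge of copies of itself. Since $A$ is a retract of $X$, the Eilenberg swindle gives $X\simeq A\vee X$. Since $X$ is a retract of $A$ and $X\simeq X\vee X$, we also have $A\simeq A\vee X$. This proves the first part.

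For the second part we may assume $G=H_1$. The maps $A'\to E^{hG}$ and $C_1\to E^{hG}$, together with the augmentations of the other $C_r$, define an orientation $A\to E^{hG}$. It is separating because its restriction to $C_1$ is. So it has a section by Proposition \ref{section}.

Let now $G$ be maximal, and let $y\colon K_0A\to\F_q$ be induced by any $E_\infty$--orientation of $E^{hG}$. The stabilizer of $y$ in $\G$ contains $G$, and it is finite by Lemma \ref{isotropy}. So it equals $G$. This says that the orientation is separating, and Proposition \ref{section} applies again.

For the third part, the Thom isomorphism identifies the maps $A\to E^{hG}$ with the characteristic classes in $(E^{hG})^0W_k$. By the first part it suffices to show that $\pi_*\bigvee_\N E^{hG}$ injects into $\prod_\N\pi_*E^{hG}$. Let $\{S/I\}$ be a cofinal tower of generalized Moore spectra of type $n$. The groups $T_I=\pi_t(E^{hG}\wedge S/I)$ are finite, because the homotopy fixed point spectral sequence has finite entries and a horizontal vanishing line \cite{DH04}. So the towers $T_I$ and $\bigoplus_\N T_I$ satisfy the Mittag-Leffler condition. The map in question is then the inclusion of $\lim_I\bigoplus_\N T_I$ in $\prod_\N\lim_IT_I$.
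\end{proof}

\appendix

\section{Computation of a Koszul homology}\label{appkoszul}

We prove Proposition \ref{koszul}. The argument follows the computation of the indecomposables of $H_*B_k$ by Ravenel and Wilson \cite[Section 4]{RW77}.

Let $F$ be the universal $p$--typical formal group law with the Araki generators $v_i$. Modulo $p$ we have $[p]_F(x)=\sum^F_{i\ge1}v_ix^{p^i}$. Consider the ring
$$S=\F_q[v_1,v_2,\dots,h_0,h_1,\dots].$$
We give $v_i$ the weight $1-p^i$ and $h_j$ the weight $1$. Each $p$--typical curve in $F$ can be written uniquely as $\sum^Fa_jx^{p^j}$, and these curves form a group \cite[Appendix A2]{Rav86}. So we can define elements $\rho_m\in S$ of weight $1$ by
\begin{equation}\label{rho}
{\sum_{m\ge1}}^F\rho_mx^{p^m}={\sum_{i\ge1,\,j\ge0}}^{\!\!F}v_ih_j^{p^i}x^{p^{i+j}}\ -_F\ {\sum_{j\ge0}}^Fh_jx^{p^{n+j}}.
\end{equation}

\begin{lemma}
There is an isomorphism of $\F_q[v_1,v_2,\dots]$--algebras
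$$\bigoplus_{k\in\Z}Q_k\cong S/(\rho_1,\rho_2,\dots)$$
under which $Q_k$ is the part of weight $k$.
\end{lemma}
\begin{proof}
By \cite[Corollary 4.7]{RW77} the Hopf ring $K_0B_*$ is generated over $\F_q[BP^*]$ by the coefficients of a series $b(x)\in K_0B_1[\![x]\!]$. The only relation is $b(s+_\Gamma t)=b(s)+_{[F]}b(t)$. Passing to indecomposables turns this into a presentation of an ordinary ring, see \cite[Section 16]{BJW95}. Thus $\bigoplus Q_k$ is the $\F_q[v_1,v_2,\dots]$--algebra which carries the universal homomorphism $b\colon\Gamma\to F$.

The $p$--typical Cartier module of $\Gamma$ has one generator $\gamma$ and the relation $\mathbf F\gamma=\mathbf V^{n-1}\gamma$ \cite[Chapter V]{Haz78}. In characteristic $p$ we have $\mathbf V\mathbf F=p$, and $\mathbf V$ is injective on the Cartier module of $F$. So a homomorphism $\Gamma\to F$ is the same as a $p$--typical curve $b(x)=\sum^Fh_jx^{p^j}$ with $[p]_F(b(x))=b(x^q)$. This equation says that all $\rho_m$ vanish.
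\end{proof}

\begin{lemma}
The sequence $\rho_1,\rho_2,\ldots$ is regular in $S$.
\end{lemma}
\begin{proof}
Give $S$ a second grading with $\deg v_i=0$ and $\deg h_j=p^j$. Then $\rho_m$ has degree at most $p^m$. Its component $\rho^0_m$ of degree $p^m$ is obtained by omitting the last sum in \eqref{rho}. It suffices to show that the $\rho_m^0$ form a regular sequence.

Over a field, $\rho_1^0,\dots,\rho^0_m$ vanish if and only if $[p]_F(b(x))$ vanishes modulo $x^{p^m+1}$. If $v_i$ and $h_j$ are the first nonzero terms of their sequences, then this series begins with $v_ih_j^{p^i}x^{p^{i+j}}$. So the zero locus is the union of the linear subspaces
$$v_1=\dots=v_a=0,\qquad h_0=\dots=h_{m-a-1}=0\qquad(0\le a\le m).$$
It has codimension $m$ for each $m$. The $m$ equations involve only finitely many variables, and polynomial rings are Cohen--Macaulay. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{koszul}]
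Put $\bar S=S/(v_1,\dots,v_n)$. The complex of the proposition computes the part of weight $k$ of
$$\Tor^S_*\big(\bar S,\,S/(\rho_1,\rho_2,\dots)\big).$$
By the last lemma this is also the Koszul homology of $\rho_1,\rho_2,\ldots$ on $\bar S$. In $\bar S$ equation \eqref{rho} gives
$$\rho_1=\dots=\rho_{n-1}=0,\qquad\rho_{n+j}=-h_j+f_j\quad(j\ge0),$$
where $f_j$ is a polynomial in $h_0,\dots,h_{j-1}$ and the $v_i$. So the $\rho_{n+j}$ can replace the $h_j$ as polynomial generators. The Koszul homology is therefore
$$\F_q[v_{n+1},v_{n+2},\dots]\otimes\Lambda(\epsilon_1,\dots,\epsilon_{n-1}).$$
The exterior generators $\epsilon_m$ have weight $1$, and the $v_i$ have negative weight. Hence the homology vanishes in all weights $k\ge n$.
\end{proof}

\section{Barycenters and permutation bases}\label{appprofinite}

We prove the two facts about profinite actions which were used in Section \ref{secsplit}. As before, $\Pi=\G/N$.

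\begin{lemma}\label{barycenter}
There are finite subgroups $H_1,\dots,H_m$ of $\G$ and a continuous map $\G^\Pi\to\coprod_i\G/H_i$ which is $\G$--equivariant and $\Pi$--invariant. Each finite subgroup of $\G$ is conjugate to a subgroup of some $H_i$.
\end{lemma}
\begin{proof}
We regard $\G$ as a group of units in the crossed product algebra $D\rtimes\Gal(\F_q/\F_p)$. For $a>v_p(|\Pi|)$, the arithmetic mean of $|\Pi|$ elements of one coset of $N_a$ lies in $\G$.

Fix $z\in\G^\Pi$. Let $\Pi_z$ be the group of all $\sigma\in\Pi$ with $\sigma z=h_\sigma z$ for some $h_\sigma\in\G$. The elements $h_\sigma$ form a finite subgroup $H$ of $\G$. Let $\Omega$ be the set of all $w\in\G^\Pi$ for which the elements $w_\tau z_\tau^{-1}$, $\tau\in\Pi$, lie in a single coset of $N_a$. It is an open and closed neighbourhood of $z$, and it is invariant under $\G$ and $\Pi_z$. For $\sigma\notin\Pi_z$ the compact orbits $\G z$ and $\G\sigma z$ are disjoint. So for large $a$ the sets $\Omega$ and $\sigma\Omega$ are disjoint as well. Define
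$$\beta\colon\Omega\lra\G,\qquad\beta(w)=\frac1{|\Pi|}\sum_{\tau\in\Pi}w_\tau z_\tau^{-1}.$$
Then $\beta(gw)=g\beta(w)$ for $g\in\G$, and $\beta(\sigma w)=\beta(w)h_\sigma$ for $\sigma\in\Pi_z$. So $\beta$ induces a $\G$--equivariant and $\Pi$--invariant map $\Pi\Omega\to\G/H$.

Finitely many of the sets $\Pi\Omega$ cover $\G^\Pi$. They are open, closed and invariant under both groups, so we can make them disjoint. This gives the required map.

A finite subgroup $G$ acts freely on $\Pi$, because $N$ is torsion free. A $G$--equivariant map $\Pi\to\G$ is a point of $\G^\Pi$ whose $\Pi$--orbit is fixed by $G$. So $G$ has a fixed point on some $\G/H_i$.
\end{proof}

\begin{lemma}\label{permutation}
Let a finite group $G$ act on a second countable profinite set $T$. Then $C(T,\F_q)$ has a basis of characteristic functions which is permuted by $G$.
\end{lemma}
\begin{proof}
Consider $G$--invariant partitions of $T$ into open and closed blocks. Call such a partition good if each block contains a point which has the same stabilizer as the block.

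Every partition into open and closed sets has a good refinement. Indeed, let $T'$ be the closed set of points whose stabilizers have maximal order. Each point of $T'$ has arbitrarily small open and closed neighbourhoods which are invariant under its stabilizer and disjoint from their other translates. Cover $T'$ by the translates of finitely many of these. Make them disjoint, and discard those which no longer meet $T'$. The remaining blocks have the required property by maximality. Their complement is open, closed and invariant, and it has smaller stabilizers. So we can proceed by induction.

Hence $T=\lim T_i$ for a sequence of good partitions $T_i$. Each projection $T_{i+1}\to T_i$ has an equivariant section $s_i$. The characteristic functions of the blocks in $T_0$ and in the sets $T_{i+1}\setminus s_i(T_i)$ form the required basis.
\end{proof}

\end{document}
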